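\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\dv}{\mathrm{div}}

\begin{document}

\title[Families of canonically polarized varieties in char. $p>0$.]{Complete families and automorphisms of smooth canonically polarized varieties in positive characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the complex numbers, a smooth family of canonically polarized varieties over a complete curve of genus at most one is isotrivial. By a theorem of Szpiro, this remains true in positive characteristic for families of curves. We show that it is false for surfaces in every characteristic $p>0$. More generally, every projective variety is the base of a smooth family of canonically polarized varieties with finite moduli map. It follows that there are smooth canonically polarized threefolds which carry a one-form and a vector field without zeros, and that every infinitesimal group scheme is the identity component of the automorphism scheme of a smooth canonically polarized variety. We also construct, for every odd $p$, a smooth canonically polarized surface which has a nontrivial global vector field and is not uniruled. This answers a question of Tziolas.
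\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety is called canonically polarized if its canonical bundle is ample. These varieties are the higher dimensional analogs of curves of genus at least two, and in characteristic zero their moduli stack has two basic features in common with the moduli stack of curves.

The first is that it is Deligne--Mumford, because a canonically polarized variety has no global vector fields. The second is that it is hyperbolic. A smooth family of canonically polarized varieties over a complete curve of genus at most one is isotrivial. This is due to Migliorini~\cite{Mi95} for surfaces and to Kov\'acs~\cite{Ko96} in all dimensions; see also~\cite{VZ01}. More generally, Viehweg conjectured that the base of a family of maximal variation is of log general type, and this is now a theorem~\cite{CP19}. A closely related result is that every one-form on a smooth projective variety of general type has a zero, so that such a variety has no smooth morphism onto a nonzero abelian variety. This was proved by Hacon and Kov\'acs~\cite{HK05} for minimal varieties and by Popa and Schnell~\cite{PS14} in general.

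In characteristic $p>0$ the first feature is lost already for surfaces. Tziolas~\cite{Tz15} proposed to find out which properties of the moduli stack survive, and began a systematic study of canonically polarized surfaces with nonreduced automorphism scheme. He showed that such surfaces are unirational and simply connected when $p$ is large compared to $K^2$~\cite{Tz22}. Schr\"oer and Tziolas~\cite{ST23,ST26} then found strong restrictions on the Lie algebra of vector fields of a surface of general type.

Less is known about the second feature. Szpiro~\cite{Sz79,Sz81} proved that a smooth family of curves of genus at least two over $\PP^1$ or over an elliptic curve is isotrivial in every characteristic. On the other hand, Moret-Bailly~\cite{MB81} constructed non-isotrivial families of abelian surfaces over $\PP^1$. For further work on the case of trivial canonical class see~\cite{RS22,Hyp26}. The two features are linked. The Frobenius pullback of a family over $\PP^1$ has global vector fields, and Szpiro's theorem is the tool used in~\cite{ST26} to exclude the Lie algebra $\mathfrak{sl}_2$ for smooth surfaces. This leads to the following problem.

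\begin{problem}
In characteristic $p>0$, which projective varieties are the base of a smooth family of canonically polarized varieties of maximal variation? Which group schemes occur as $\Aut^0(X)$ for a smooth canonically polarized variety $X$?
\end{problem}

We answer both questions. The main result is the following.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item There is a smooth projective morphism $f\colon X\to\PP^1_k$ such that $\omega_{X/\PP^1}$ is ample on $X$ and every fiber is a connected surface with ample cotangent bundle.
\item Let $B$ be any projective variety of dimension $d$ over $k$. There is a smooth projective morphism $Y\to B$, with connected fibers of dimension $3(d+1)$, such that $\omega_{Y/B}$ is ample on $Y$. It can be chosen so that, in addition, $\omega_Y$ is ample if $B$ is smooth, and a given action of a finite group scheme on $B$ lifts to $Y$.
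\end{enumerate}
In both cases the fibers are canonically polarized and contain no rational curves, and each fiber is isomorphic to only finitely many others.
\end{theorem}

Thus Szpiro's theorem does not extend to surfaces, and Viehweg's conjecture is false in every positive characteristic, even over complete bases. The fibers of $f$ have no vector fields. Hence the moduli stack of smooth canonically polarized surfaces contains complete rational curves inside the open substack where it is Deligne--Mumford.

The theorems of Hacon--Kov\'acs and Popa--Schnell fail as well.

\begin{corollary}\label{forms}
Let $k$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item For every elliptic curve $E$ there is a smooth canonically polarized threefold $T$ with a smooth morphism $T\to E$. It contains no rational curves, and it has a one-form without zeros and a vector field without zeros. The vector field generates a free action of $\mu_p$ if $E$ is ordinary, and of $\alpha_p$ if $E$ is supersingular.
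\item Every abelian variety is the image of a smooth canonically polarized variety under a smooth morphism.
\item Every finite commutative group scheme acts freely on a smooth canonically polarized variety which contains no rational curves.
\end{enumerate}
\end{corollary}

The automorphism scheme of a smooth canonically polarized variety is finite. The next theorem says that this is the only restriction on its identity component.

\begin{theorem}\label{aut}
Let $G$ be a finite group scheme over an algebraically closed field of characteristic $p>0$. There is a smooth canonically polarized variety $W$ such that $G\subset\Aut(W)$ and $\Aut^0(W)=G^0$.
\end{theorem}

Brion and Schr\"oer~\cite{BS} realized every connected group scheme of finite type as $\Aut^0$ of a projective scheme. The point of Theorem~\ref{aut} is that $W$ is smooth and has ample canonical bundle, so that it is a point of the moduli stack under discussion. We do not determine the group of components of $\Aut(W)$.

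The last result concerns surfaces. Shepherd-Barron~\cite{SB96} found non-uniruled surfaces of general type with vector fields in characteristic $2$. In the last section of~\cite{Tz15}, Tziolas asked whether smooth canonically polarized examples exist for $p>2$, and he recorded the question again in~\cite{Tz22}. They exist for every $p$.

\begin{theorem}\label{surface}
Let $k$ be an algebraically closed field of characteristic $p>2$. There is a smooth canonically polarized surface $X$ over $k$ with
\[
\mu_p\subset\Aut(X),\qquad K_X^2=p^2(p^2-2),\qquad c_2(X)=p^2,
\]
which admits a generically finite, purely inseparable morphism onto an abelian surface. In particular $X$ is not uniruled, and $\pi_1^{et}(X)$ is infinite.
\end{theorem}

Several of the ideas used below come from earlier work. Dividing a fixed surface by a pencil of foliations is Moret-Bailly's method~\cite{MB81}, and the abelian schemes of Section~\ref{sec-base} are its higher dimensional version~\cite{RS22}. Passing to an \'etale cover of a product of curves in order to extract a root of a divisor goes back to Kodaira~\cite{Kod67}. Producing vector fields by Frobenius base change is the method of~\cite{ST26}, where singular fibers force the resulting surfaces to be singular. The surfaces of Theorem~\ref{surface} are built from two successive inseparable covers, as are some of the surfaces in~\cite{SB96}. The new ingredient in Theorem~\ref{main} is a surface of general type to which Moret-Bailly's method applies.

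The paper is organized as follows.

Sections~\ref{sec-prelim} and~\ref{sec-quot} collect the facts that we need about quotients by foliations and about the variation of a family. Section~\ref{sec-strategy} explains the plan of the proof of Theorem~\ref{main}.

In Section~\ref{sec-herm} we construct a smooth projective surface $S$ with $\Omega_S\cong M\oplus M$, where $M$ is ample. In Section~\ref{sec-line} we show that the resulting pencil of line subbundles of $T_S$ consists of foliations, and deduce the first part of Theorem~\ref{main}.

Section~\ref{sec-base} contains the proofs of the second part of Theorem~\ref{main} and of Corollary~\ref{forms}. Theorem~\ref{aut} is proved in Section~\ref{sec-aut}. Theorem~\ref{surface} is proved in Section~\ref{sec-ex}, which is independent of the other constructions.

\section{Preliminaries.}\label{sec-prelim}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Varieties are integral, and points are closed points. A \emph{family} is a smooth projective morphism with connected fibers. Numerical equivalence is denoted by $\equiv$.

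A vector bundle on a projective variety is ample if its pullback by a finite surjective morphism is ample, and an extension of ample bundles is ample~\cite{Ha66}. An ample bundle on a smooth projective curve has no nonzero map to a line bundle of degree at most zero. It follows that a smooth projective surface with ample cotangent bundle has no nonzero vector fields and contains no rational curves.

By a \emph{foliation} on a smooth variety $Y$ we always mean a line subbundle $\FF\subset T_Y$ which is closed under $p$-th powers of derivations. Since $T_Y/\FF$ is torsion free, this condition can be checked at the generic point. The quotient $Y/\FF$ has the same underlying space as $Y$, and its structure sheaf consists of the functions killed by $\FF$.

\begin{proposition}[\cite{Ek87}]\label{ekedahl}
Let $\FF$ be a foliation on a smooth projective variety $Y$. Then $X=Y/\FF$ is a smooth projective variety, the map $\pi\colon Y\to X$ is finite and purely inseparable of degree $p$, and there is an exact sequence
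\[
0\to\FF\to T_Y\xrightarrow{\,d\pi\,}\pi^*T_X\to\FF^{\otimes p}\to0.
\]
\end{proposition}

\begin{proposition}[{\cite[\S12]{Mu70}}]\label{quotient}
Let a finite group scheme $G$ act on a projective variety $B$. Then the quotient $B/G$ exists and $B\to B/G$ is finite. If $G$ acts freely on an open subset $U$, then $U\to U/G$ is a $G$-torsor.
\end{proposition}

The variety $B/G$ is projective. Indeed, $B/G^0$ is finite over a Frobenius twist of $B$, and $B/G$ is its quotient by a finite group.

\begin{proposition}[{\cite[Corollaries 6.2 and 6.4]{MFK}}]\label{rigidity}
Consider abelian schemes over a connected noetherian base. A morphism between them which preserves the zero section is a homomorphism. Two homomorphisms which agree on one fiber are equal.
\end{proposition}

\section{Quotients of families by foliations.}\label{sec-quot}

\begin{lemma}\label{relative}
Let $g\colon Y\to B$ be a family over a smooth projective variety, and let $\FF\subset T_{Y/B}$ be a foliation with quotient $\pi\colon Y\to X$. Then $g=f\pi$ for a family $f\colon X\to B$, and there is an exact sequence
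\[
0\to T_{Y/B}/\FF\to\pi^*T_{X/B}\to\FF^{\otimes p}\to0.
\]
In particular, $\pi^*\omega_{X/B}\cong\omega_{Y/B}\otimes\FF^{\otimes(1-p)}$.
\end{lemma}

\begin{proof}
Functions on $B$ are killed by $\FF$, so $g$ factors through a morphism $f\colon X\to B$. The differential of $g$ is everywhere surjective, hence so is the differential of $f$. As $X$ and $B$ are smooth, $f$ is smooth. Its fibers are homeomorphic to those of $g$, so they are connected.

The map $d\pi$ is compatible with the surjections of $T_Y$ and $\pi^*T_X$ onto $g^*T_B$. By the snake lemma, $T_{Y/B}\to\pi^*T_{X/B}$ has the same kernel and cokernel as $d\pi$. The result now follows from Proposition~\ref{ekedahl}.
\end{proof}

The next lemma explains why the last assertion of Theorem~\ref{main} follows from ampleness.

\begin{lemma}\label{variation}
Let $X\to B$ be a family over a projective variety, and suppose that $\omega_{X/B}$ is ample on $X$. Then the fibers are canonically polarized, and each of them is isomorphic to only finitely many others.
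\end{lemma}

\begin{proof}
The first statement is clear. Let $X_0$ be a fiber and let $r=\dim X_0$. Isomorphisms preserve canonical bundles, so the scheme $I=\mathrm{Isom}_B(X_0\times B,X)$ is of finite type. Suppose that its image in $B$ is infinite. Then $I$ contains an irreducible curve which is not contracted in $B$. Let $B'$ be the smooth projective model of this curve, and put $X'=X\times_BB'$.

The morphism $B'\to B$ is finite, so $\omega_{X'/B'}$ is ample on $X'$. By construction there is a birational map $X_0\times B'\dashrightarrow X'$ over $B'$. It is defined outside a subset of codimension two, so pulling back forms gives injections
\[
H^0(X',\omega_{X'/B'}^{\otimes n})\hookrightarrow H^0(X_0\times B',\omega_{X_0\times B'/B'}^{\otimes n})=H^0(X_0,\omega_{X_0}^{\otimes n}).
\]
The dimension on the left grows like $n^{r+1}$ and the dimension on the right like $n^r$. This is a contradiction.
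\end{proof}

\section{Strategy of the proof of Theorem~\ref{main}.}\label{sec-strategy}

Suppose that $S$ is a smooth projective surface with $\Omega_S\cong M\oplus M$ for a line bundle $M$. Then $T_S$ contains a pencil of line subbundles $\FF_t\cong M^{-1}$, $t\in\PP^1$. If all of them are foliations, the quotients $S/\FF_t$ form a family over $\PP^1$. When $S$ is a product of two supersingular elliptic curves, $M$ is trivial and this is Moret-Bailly's family.

We need $M$ to be ample. In characteristic zero this is impossible, by Bogomolov's theorem on line bundles in $\Omega_S$. In characteristic $p$ we start from the square of a curve $C$, whose cotangent bundle is the sum of two non-isomorphic line bundles. The graph of Frobenius and its transpose are tangent to the two rulings of $C\times C$. Hence a tame cover branched along these two curves still has split cotangent bundle, but the summands have changed. If $C$ is the Hermitian curve of degree $q+1$ and the ramification index is $q-1$, the two summands become isomorphic. An explicit rational function then shows that every $\FF_t$ is a foliation.

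Once one family over $\PP^1$ is available, it can be pulled back to elliptic curves. This gives canonically polarized varieties which are smooth over products of supersingular elliptic curves. Applying Moret-Bailly's construction to these products gives families over $\PP^{n-1}$ for every $n$, and hence over every projective variety.

\section{Covers of the square of a Hermitian curve.}\label{sec-herm}

Fix a power $q\geq3$ of $p$ and put $m=q-1$. Then $m\geq2$ and $m$ is prime to $p$. Let $C\subset\PP^2$ be the smooth curve with affine equation
\[
y^q+y=x^{q+1}.
\]
It has a single point $\infty$ on the line at infinity, which cuts out the divisor $H=(q+1)\infty$. Since $dy=x^qdx$, the form $dx$ generates $\Omega_C$ on the affine part. As $\deg K_C=(q+1)(q-2)$, we get
\begin{equation}\label{eq-dx}
\dv(dx)=(q-2)H.
\end{equation}

Let $\Phi\colon C\to C$ be the $k$-morphism $(x,y)\mapsto(x^{q^2},y^{q^2})$. On $C\times C$ let $(x_1,y_1,x_2,y_2)$ be the coordinates, let $\Delta$ be the diagonal, and put
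\[
H_i=pr_i^*H,\qquad\Gamma_1=\{(\Phi(P),P)\mid P\in C\},\qquad\Gamma_2=\{(P,\Phi(P))\mid P\in C\}.
\]
Define rational functions
\[
a=y_1+y_2^q-x_1x_2^q,\qquad b=y_2+y_1^q-x_2x_1^q,\qquad\delta=x_1-x_2.
\]
From the equation of $C$ and from $dy_i=x_i^qdx_i$ it follows that
\begin{equation}\label{eq-ab}
a+b=\delta^{q+1},\qquad da=\delta^qdx_1,\qquad db=-\delta^qdx_2.
\end{equation}

\begin{lemma}\label{divisors}
We have $\dv(a)=q\Delta+\Gamma_1-H_1-qH_2$ and $\dv(b)=q\Delta+\Gamma_2-H_2-qH_1$. In particular,
\[
\dv(b/a)=\Gamma_2-\Gamma_1+m(H_2-H_1).
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $a$. The divisor $N=\dv(a)+H_1+qH_2$ is the divisor of zeros of the form
\[
Y_1Z_2^q+Z_1Y_2^q-X_1X_2^q
\]
of bidegree $(1,q)$ in the homogeneous coordinates. For every fixed second point this is a nonzero linear form in the first point. Hence $N$ contains no fiber of $pr_2$, and it is determined by its restrictions to the general fibers of $pr_2$.

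Fix an affine point $P=(x_2,y_2)$ of $C$. The line $a=0$ is parametrized by $x_1$, with $y_1=x_1x_2^q-y_2^q$, and it passes through $P$ and $\Phi(P)$. Along this line
\[
y_1^q+y_1-x_1^{q+1}=-(x_1-x_2)^q\,(x_1-x_2^{q^2}).
\]
So the line cuts out $qP+\Phi(P)$ on $C$. Since $\Delta$ and $\Gamma_1$ are sections of $pr_2$, we conclude that $N=q\Delta+\Gamma_1$.
\end{proof}

\begin{proposition}\label{cover}
There are a smooth projective surface $S$ and a finite separable morphism $\rho=(\rho_1,\rho_2)\colon S\to C\times C$ with the following properties.
\begin{enumerate}
\item There is $z\in k(S)$ such that $z^m=-b/a$.
\item $\rho^*\Gamma_i=mR_i$ for reduced divisors $R_1$ and $R_2$.
\item The differentials of $\rho_1$ and $\rho_2$ induce an isomorphism
\[
\rho_1^*\omega_C\big((m-1)R_1\big)\oplus\rho_2^*\omega_C\big((m-1)R_2\big)\xrightarrow{\ \sim\ }\Omega_S.
\]
\end{enumerate}
\end{proposition}

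\begin{proof}
Let $C'\to C$ be the maximal connected abelian \'etale cover of exponent $m$. Pullback to $C'$ kills $H^1_{et}(C,\mathbb Z/m)$. It also kills $H^2_{et}(C,\mathbb Z/m)$, because the degree of the cover is divisible by $m$. By the K\"unneth formula, the \'etale cover $C'\times C'\to C\times C$ kills $H^2_{et}(C\times C,\mu_m)$.

Let $\Gamma_i'$ be the preimage of $\Gamma_i$ in $C'\times C'$. By the Kummer sequence, the class of $\Gamma'_1$ is divisible by $m$ in $\mathrm{Pic}(C'\times C')$. So there is a rational function $g_1$ on $C'\times C'$ whose divisor is congruent to $\Gamma_1'$ modulo $m$. By Lemma~\ref{divisors}, the divisor of $g_2=-g_1b/a$ is congruent to $\Gamma_2'$ modulo $m$. Let $S$ be the normalization of $C'\times C'$ in the field
\[
k(C'\times C')\big(g_1^{1/m},g_2^{1/m}\big).
\]
Then $z=g_2^{1/m}/g_1^{1/m}$ satisfies (1).

The remaining assertions are local. Take a point of $C'\times C'$, with image $Q=(P_1,P_2)$ in $C\times C$. Its complete local ring is $k[[u_1,u_2]]$, where $u_i$ is a local parameter of $C$ at $P_i$. If $Q\in\Gamma_1$, then $\Gamma_1$ has a local equation $f_1=u_1-\psi(u_2)$, where $\psi$ is the expansion of $\Phi^*u_1$ at $P_2$. This is a power series in $u_2^p$. If $Q\notin\Gamma_1$, put $f_1=u_1$. Define $f_2$ symmetrically. In all cases
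\[
df_1=du_1,\qquad df_2=du_2,
\]
so $f_1,f_2$ are formal coordinates.

Every unit of $k[[f_1,f_2]]$ is an $m$-th power. Hence, up to $m$-th powers, $g_i$ equals $f_i$ if $Q\in\Gamma_i$, and equals $1$ otherwise. The complete local ring of $S$ at a point above the chosen one is therefore $k[[s_1,s_2]]$, where
\[
s_i^m=f_i\quad\text{if }Q\in\Gamma_i,\qquad\qquad s_i=f_i\quad\text{if }Q\notin\Gamma_i.
\]
This proves that $S$ is smooth and that (2) holds. Finally $du_i=ms_i^{m-1}ds_i$ in the first case and $du_i=ds_i$ in the second. This proves (3).
\end{proof}

From now on we regard $x_i$, $a$, $b$ and $\delta$ as functions on $S$. Put
\[
L_i=\rho^*H_i+R_i,\qquad M=\OO_S\big((q-2)L_1\big),\qquad\theta_1=dx_1,\qquad\theta_2=z^{2-q}dx_2.
\]

\begin{theorem}\label{splitting}
The line bundle $M$ is ample, and $\Omega_S=M\theta_1\oplus M\theta_2$ inside the sheaf of rational one-forms.
\end{theorem}

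\begin{proof}
We have $m-1=q-2$. Hence \eqref{eq-dx} and Proposition~\ref{cover}(3) give
\[
\Omega_S=\OO_S\big((q-2)L_1\big)\,dx_1\oplus\OO_S\big((q-2)L_2\big)\,dx_2.
\]
By Lemma~\ref{divisors} and Proposition~\ref{cover}(1),(2), we have $\dv(z)=L_2-L_1$. Therefore $\OO_S((q-2)L_2)=z^{2-q}M$, which gives the decomposition.

Since $q>2$, it remains to show that $L_1$ is ample. Recall that $L_1\sim L_2$, and let $Z\subset S$ be an integral curve. If $Z\not\subset R_1\cup R_2$, then
\[
2L_1\cdot Z=(L_1+L_2)\cdot Z\geq\rho^*(H_1+H_2)\cdot Z>0.
\]
If $Z\subset R_1$, then $Z\not\subset R_2$ and $\rho_2$ is not constant on $Z$. So $L_1\cdot Z=L_2\cdot Z\geq\rho^*H_2\cdot Z>0$. The case $Z\subset R_2$ is symmetric. As $L_1$ is a nonzero effective divisor, it also follows that $L_1^2>0$. By the Nakai--Moishezon criterion, $L_1$ is ample.
\end{proof}

\section{Families over the projective line.}\label{sec-line}

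We keep the notation of Section~\ref{sec-herm}. Let $t$ be an affine coordinate on $\PP^1$. By Theorem~\ref{splitting}, the relative one-form $\theta_1+t\theta_2$ spans a line subbundle
\[
M\boxtimes\OO(-1)\subset\Omega_{S\times\PP^1/\PP^1}=(M\boxtimes\OO)^{\oplus2},
\]
with quotient $M\boxtimes\OO(1)$. Let $\FF\subset T_{S\times\PP^1/\PP^1}$ be its annihilator. This is a line subbundle, and
\begin{equation}\label{eq-F}
\FF\cong M^{-1}\boxtimes\OO(-1),\qquad T_{S\times\PP^1/\PP^1}/\FF\cong M^{-1}\boxtimes\OO(1).
\end{equation}

\begin{proposition}\label{closed}
$\FF$ is a foliation.
\end{proposition}

\begin{proof}
In this proof $d$ denotes the differential relative to $\PP^1$, so that $dt=0$. Consider the rational function
\[
\xi=\frac{x_1+tzx_2}{1+tz}=x_2+\frac{\delta}{1+tz}.
\]

\textbf{Claim:} $(1+tz)^2\,d\xi=(1+tz^q)(\theta_1+t\theta_2)$.

Take the logarithmic derivative of $z^{q-1}=-b/a$. Since $q-1=-1$ in $k$, the equations \eqref{eq-ab} give
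\[
\frac{dz}{z}=\frac{da}{a}-\frac{db}{b}=\delta^q\Big(\frac{dx_1}{a}+\frac{dx_2}{b}\Big).
\]
Multiply by $z\delta$ and use $\delta^{q+1}=a+b$ and $b/a=-z^{q-1}$. We obtain
\[
\delta\,dz=z\Big(1+\frac ba\Big)dx_1+z\Big(1+\frac ab\Big)dx_2=(z-z^q)\,dx_1+(z-z^{2-q})\,dx_2.
\]
Consequently
\begin{align*}
(1+tz)^2\,d\xi&=(1+tz)(dx_1+tz\,dx_2)-t\delta\,dz\\
&=(1+tz^q)\,dx_1+(t^2z^2+tz^{2-q})\,dx_2\\
&=(1+tz^q)(dx_1+tz^{2-q}dx_2),
\end{align*}
which proves the claim.

By the claim, the generic stalk of $\FF$ consists of the derivations of $k(S)(t)$ over $k$ which kill $t$ and $\xi$. If a derivation kills $t$ and $\xi$, then so does its $p$-th power. Hence $\FF$ is a foliation.
\end{proof}

\begin{remark}
The function $\xi$ has a geometric meaning. The curve $C$ is the locus of isotropic lines of a Hermitian form $h$ on $k^3$. A general point of $S$ determines two isotropic vectors $v=(x_1,y_1,1)$ and $w=z(x_2,y_2,1)$, and the equation $z^m=-b/a$ says that $h(v,w)=-h(w,v)$. The function $\xi$ is the first affine coordinate of the point $[v+tw]\in\PP^2$.
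\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $\pi\colon S\times\PP^1\to X$ be the quotient by $\FF$. By Lemma~\ref{relative} and \eqref{eq-F}, we get a family $f\colon X\to\PP^1$ and an exact sequence
\begin{equation}\label{eq-omega}
0\to M^{\otimes p}\boxtimes\OO(p)\to\pi^*\Omega_{X/\PP^1}\to M\boxtimes\OO(-1)\to0.
\end{equation}
Therefore
\[
\pi^*\omega_{X/\PP^1}\cong M^{\otimes(p+1)}\boxtimes\OO(p-1).
\]
This line bundle is ample, and $\pi$ is finite and surjective. Hence $\omega_{X/\PP^1}$ is ample.

Restrict \eqref{eq-omega} to $S\times\{t\}$. We see that the pullback of $\Omega_{X_t}$ under the finite surjective morphism $S\to X_t$ is an extension of $M$ by $M^{\otimes p}$. So $\Omega_{X_t}$ is ample, and in particular $X_t$ contains no rational curves. By Lemma~\ref{variation}, each fiber is isomorphic to only finitely many others.
\end{proof}

\begin{remark}
The sequence \eqref{eq-omega} gives $K_{X_t}^2=(p+1)^2M^2/p$ and $c_2(X_t)=M^2$. The second number equals $c_2(S)$, as it must, since $S\to X_t$ is a universal homeomorphism. The fiber dimension in Theorem~\ref{main}(1) is the smallest possible, by Szpiro's theorem.
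\end{remark}

\section{Families over an arbitrary base.}\label{sec-base}

Let $f\colon X\to\PP^1$ be the family of Section~\ref{sec-line}. Fix a supersingular elliptic curve $E$. Its Frobenius kernel $E[F]$ is isomorphic to $\alpha_p$. If $p$ is odd, let $\sigma$ be the automorphism $-1$ of $E$. If $p=2$, then $E$ is the curve $y^2+y=x^3$, and we let $\sigma$ be an automorphism of order $3$ which fixes the origin. The automorphism $\sigma$ will only be needed in Section~\ref{sec-aut}. Choose a finite morphism
\[
\lambda\colon E\to\PP^1
\]
which factors through $(E/E[F])/\langle\sigma\rangle$.

Let $n\geq1$ and $A=E^n$, and let $P\cong\PP^{n-1}$ be the space of lines in $\Lie(A)$. The bracket and the $p$-th power map of $\Lie(A)$ are zero. So the tautological subbundle
\[
\OO_P(-1)\subset\Lie(A)\otimes\OO_P
\]
is a restricted Lie subalgebra. It is the Lie algebra of a finite flat subgroup scheme $N\subset A[F]\times P$ of order $p$ over $P$. The quotient
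\[
\cA=(A\times P)/N
\]
is an abelian scheme over $P$; compare~\cite{MB81,RS22}.

The scheme $\cA$ is also the quotient of $A\times P$ by the foliation $\OO_A\boxtimes\OO_P(-1)$. The relative canonical bundle of an abelian scheme is pulled back from the base. Hence Lemma~\ref{relative} shows that
\begin{equation}\label{eq-hodge}
\omega_{\cA/P}\ \text{is the pullback of}\ \OO_P(p-1).
\end{equation}

The morphism $\lambda^n\colon A\to(\PP^1)^n$ is invariant under $A[F]$, so it induces a morphism $\cA\to(\PP^1)^n$. The resulting map $\cA\to P\times(\PP^1)^n$ is finite, because its composition with the surjection $A\times P\to\cA$ is finite.

Now let $B$ be a projective variety and let $\varphi\colon B\to P$ be a finite morphism. Define
\begin{equation}\label{eq-Y}
\cA_B=\cA\times_PB,\qquad Y=\cA_B\times_{(\PP^1)^n}X^n.
\end{equation}

\begin{proposition}\label{Y}
With this notation the following hold.
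\begin{enumerate}
\item $Y\to\cA_B$ is a family whose fibers are products of $n$ surfaces with ample cotangent bundle.
\item $Y\to B$ is a family of relative dimension $3n$ whose fibers contain no rational curves, and $\omega_{Y/B}$ is ample.
\item If $B$ is smooth and $\omega_B\otimes\varphi^*\OO_P(p-1)$ is ample, then $Y$ is a smooth canonically polarized variety.
\item If a finite group scheme $G$ acts on $B$ and $\varphi$ is $G$-invariant, then the action lifts to $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
The morphism $Y\to\cA_B$ is a base change of $f^n\colon X^n\to(\PP^1)^n$, which proves (1). It follows that $Y\to B$ is a family of relative dimension $2n+n$. A rational curve in one of its fibers would be contracted in the abelian scheme $\cA_B$, and this is impossible by (1).

The projection $Y\to B\times X^n$ is a base change of $\cA_B\to B\times(\PP^1)^n$, so it is finite. We have $\omega_{Y/B}=\omega_{Y/\cA_B}\otimes\omega_{\cA_B/B}$, where the second factor is pulled back to $Y$. By \eqref{eq-hodge}, this is the pullback of the ample line bundle
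\[
\varphi^*\OO_P(p-1)\boxtimes\omega_{X/\PP^1}\boxtimes\cdots\boxtimes\omega_{X/\PP^1}
\]
on $B\times X^n$. This proves (2). If $B$ is smooth, then $\omega_Y$ is obtained by replacing the first factor by $\omega_B\otimes\varphi^*\OO_P(p-1)$, which proves (3).

Finally, $Y$ is the base change by $\varphi$ of a family over $P$. So $G$ acts on $Y$ through the factor $B$, which proves (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let $G$ be the given finite group scheme, or the trivial group if none is given. Take $n=d+1$. Embed $B/G$ by a high power of an ample line bundle, and project linearly to obtain a finite morphism $B/G\to\PP^d=P$. Let $\varphi$ be its composition with $B\to B/G$. If $B$ is smooth and the power is high enough, then $\omega_B\otimes\varphi^*\OO_P(p-1)$ is ample. The theorem follows from Proposition~\ref{Y} and Lemma~\ref{variation}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{forms}]
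(1) Here $E$ denotes an arbitrary elliptic curve. Choose a finite morphism $E\to\PP^1$ which factors through $E/E[F]$, and put $T=X\times_{\PP^1}E$. Then $T\to E$ is a family. The line bundle $\omega_T\cong\omega_{T/E}$ is the pullback of $\omega_{X/\PP^1}$ under the finite morphism $T\to X$, so it is ample. Neither $E$ nor the fibers of $T\to E$ contain rational curves, hence $T$ contains none.

Since $T\to E$ is smooth, a nonzero one-form on $E$ pulls back to a one-form without zeros. The group scheme $E[F]$ is $\mu_p$ or $\alpha_p$ according as $E$ is ordinary or supersingular. It acts on $T$ by translation on the second factor, and this action is free. The corresponding vector field lifts a nonzero invariant vector field of $E$, so it has no zeros.

(2) This is a special case of Theorem~\ref{main}(2).

(3) A finite commutative group scheme $G$ over $k$ is a subgroup scheme of an abelian variety $B$~\cite[Th\'eor\`eme 3.1.1]{BBM}. Apply Theorem~\ref{main}(2) to the action of $G$ on $B$ by translations. The action on $Y$ is free because the action on $B$ is free. Neither $B$ nor the fibers of $Y\to B$ contain rational curves, hence $Y$ contains none.
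\end{proof}

\section{The identity component of the automorphism scheme.}\label{sec-aut}

This section is devoted to the proof of Theorem~\ref{aut}. We keep the notation $E$, $\sigma$, $A$, $P$, $N$ and $\cA$ of Section~\ref{sec-base}.

Let $G$ be a finite group scheme. Choose a faithful representation $G\subset\mathrm{GL}(V)$ which has the trivial representation as a direct summand. Then the scheme theoretic intersection of $G$ with the scalars is trivial. Let $B$ be the projective space of lines in $\mathrm{End}(V)\oplus\mathrm{End}(V)$, on which $G$ acts by left multiplication. The action is free on the open set $U\subset B$ where at least one of the two endomorphisms is invertible. The complement of $U$ has codimension two.

Embed $B/G$ as a closed subscheme of a projective space $P=\PP^{n-1}$, and let $\varphi\colon B\to B/G\subset P$ be the composition. We use a sufficiently high power of an ample line bundle, so that $\omega_B\otimes\varphi^*\OO_P(p-1)$ is ample. Define $Y$ by \eqref{eq-Y}. By Proposition~\ref{Y}, it is a smooth canonically polarized variety with an action of $G$.

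The variety $Y$ may have additional vector fields, tangent to the fibers of $Y\to B$. We remove them by a twist. The diagonal action of $\sigma$ on $A$ induces a scalar on $\Lie(A)$. So it preserves $N$ and descends to $\cA$. The morphism $\cA\to(\PP^1)^n$ is $\sigma$-invariant by the choice of $\lambda$. Hence $\sigma$ acts on $Y$ over $B$, and this action commutes with $G$.

\begin{lemma}\label{vertical}
The space $H^0(Y,T_{Y/B})$ has no nonzero $\sigma$-invariant element.
\end{lemma}

\begin{proof}
The fibers of $Y\to\cA_B$ are connected and, by Proposition~\ref{Y}(1), have no nonzero vector fields. So there is a $\sigma$-equivariant injection
\[
H^0(Y,T_{Y/B})\hookrightarrow H^0(\cA_B,T_{\cA_B/B})=H^0(B,\Lie(\cA_B/B)).
\]
As an endomorphism of $\cA_B$, $\sigma$ satisfies $\sigma+1=0$ if $p$ is odd, and $\sigma^2+\sigma+1=0$ if $p=2$. An invariant section of $\Lie(\cA_B/B)$ is therefore killed by $2$ in the first case and by $3$ in the second. In both cases it is zero.
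\end{proof}

Let $Z$ be a smooth projective curve of genus at least two on which the cyclic group $\langle\sigma\rangle$ acts freely. For example, take a connected cyclic \'etale cover of a curve of genus two. Put
\[
W=(Y\times Z)/\langle\sigma\rangle.
\]
The quotient map is \'etale, so $W$ is a smooth canonically polarized variety. The group scheme $G$ acts on $W$, compatibly with its faithful action on $B$. Hence $G\subset\Aut(W)$.

\begin{proof}[Proof of Theorem~\ref{aut}]
Let $(\Lambda,\mathfrak m)$ be a local Artin $k$-algebra with residue field $k$. Call a $\Lambda$-automorphism \emph{infinitesimal} if it is the identity modulo $\mathfrak m$. We will show that every infinitesimal automorphism $\gamma$ of $W_\Lambda$ lies in $G(\Lambda)$. Then $G$ and $\Aut(W)$ have the same complete local ring at the identity, and so $\Aut^0(W)=G^0$.

\textbf{Step 1.} \emph{Descent of $\gamma$.}

Since $Y\times Z\to W$ is \'etale, $\gamma$ lifts uniquely to an infinitesimal automorphism of $(Y\times Z)_\Lambda$. By uniqueness, the lift commutes with $\sigma$.

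An infinitesimal automorphism is the identity on the underlying space, so it is just an automorphism of the structure sheaf. It therefore descends along any morphism $h$ with $h_*\OO=\OO$. This is the infinitesimal form of Blanchard's lemma. Apply it to the two projections of $Y\times Z$, and then to $Y\to\cA_B\to B$. The automorphism induced on $Z_\Lambda$ is trivial, because $H^0(Z,T_Z)=0$. Thus the lift of $\gamma$ has the form $\gamma_Y\times\mathrm{id}$, where $\gamma_Y$ commutes with $\sigma$. Moreover $\gamma_Y$ covers compatible infinitesimal automorphisms $\gamma_\cA$ of $(\cA_B)_\Lambda$ and $\gamma_B$ of $B_\Lambda$.

\textbf{Step 2.} \emph{We have $\varphi\circ\gamma_B=\varphi$ as morphisms $B_\Lambda\to P$.}

Write $\varphi_1=\varphi$ and $\varphi_2=\varphi\circ\gamma_B$, and let $\cA_i=\varphi_i^*\cA$. These are abelian schemes over $B_\Lambda$. They come with quotient isogenies
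\[
\pi_i\colon A\times B_\Lambda\to\cA_i,\qquad\ker\pi_i=\varphi_i^*N.
\]
The automorphism $\gamma_\cA$ gives an isomorphism of $B_\Lambda$-schemes $\cA_1\to\cA_2$ which is the identity modulo $\mathfrak m$. After composing with a translation, we get an isomorphism $\iota$ which preserves the zero section and is still the identity modulo $\mathfrak m$.

By Proposition~\ref{rigidity}, $\iota$ is a homomorphism and $\iota\pi_1=\pi_2$. Hence $\varphi_1^*N=\varphi_2^*N$ as subgroup schemes of $A\times B_\Lambda$. Passing to Lie algebras, we find that $\varphi_1^*\OO_P(-1)$ and $\varphi_2^*\OO_P(-1)$ are the same subbundle of $\Lie(A)\otimes\OO_{B_\Lambda}$. This means that $\varphi_1=\varphi_2$.

\textbf{Step 3.} \emph{The automorphism $\gamma_B$ lies in $G(\Lambda)$.}

Since $B/G\to P$ is a closed immersion, Step 2 says that $\gamma_B$ is an automorphism over $B/G$. By Proposition~\ref{quotient}, $U\to U/G$ is a $G$-torsor. So there is a morphism $g\colon U_\Lambda\to G$ such that $\gamma_B(u)=g(u)\cdot u$ on $U_\Lambda$. The complement of $U$ has codimension two, hence $H^0(U_\Lambda,\OO)=\Lambda$. As $G$ is affine, $g$ is an element of $G(\Lambda)$. It agrees with $\gamma_B$ on $U_\Lambda$, hence on $B_\Lambda$, and it is trivial modulo $\mathfrak m$.

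\textbf{Step 4.} \emph{Conclusion.}

Replacing $\gamma$ by $g^{-1}\gamma$, we may assume that $\gamma_B$ is the identity. Suppose that $\gamma_Y$ is not the identity, and let $j\geq1$ be maximal such that $\gamma_Y$ is the identity modulo $\mathfrak m^j$. Its reduction modulo $\mathfrak m^{j+1}$ is then given by a nonzero element of
\[
H^0(Y,T_{Y/B})\otimes_k\mathfrak m^j/\mathfrak m^{j+1}.
\]
This element is $\sigma$-invariant, because $\gamma_Y$ commutes with $\sigma$. This contradicts Lemma~\ref{vertical}. Hence $\gamma_Y$ is the identity, and so is $\gamma$.
\end{proof}

\section{Examples of non-uniruled surfaces with vector fields.}\label{sec-ex}

In this section we prove Theorem~\ref{surface}. We assume that $p>2$, and the notation is independent of the previous sections.

Let $E_1$ be an ordinary elliptic curve, and let $F\colon E_1\to E=E_1^{(p)}$ be its relative Frobenius. Put
\[
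A=E\times E,\qquad A_1=E_1\times E,\qquad\nu=F\times\mathrm{id}\colon A_1\to A.
\]
Choose distinct points $a_1,\dots,a_p\in E$ and distinct points $b_1,\dots,b_p\in E$, and consider the divisor
\[
D=\sum_{i=1}^pE\times\{a_i\}+\sum_{j=1}^p\{(Q,Q+b_j)\mid Q\in E\}
\]
on $A$. It is ample, and its components are sections of the first projection. It has exactly $p^2$ singular points, and at each of them two components meet transversally. The divisor $D$ is algebraically equivalent to $p$ times a divisor, and $\mathrm{Pic}^0(A)$ is a divisible group. So $\OO_A(D)\cong L^{\otimes p}$ for a line bundle $L$.

Since $E_1$ is ordinary, it has a line bundle $\tau$ of order $p$. Fix a trivialization of $\tau^{\otimes p}$. If $e$ is a local generator of $\tau$, the trivializing section has the form $\varepsilon e^{\otimes p}$ for a unit $\varepsilon$. The forms $d\varepsilon/\varepsilon$ glue to a global one-form on $E_1$. This form is nonzero. Otherwise every $\varepsilon$ would be a $p$-th power, and the local $p$-th roots of the trivializing section would glue to a trivialization of $\tau$. As $E_1$ is an elliptic curve, it follows that
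\begin{equation}\label{eq-eps}
d\varepsilon\ \text{has no zeros.}
\end{equation}

Put $\mathcal L=\nu^*L\otimes pr_1^*\tau$, so that $\mathcal L^{\otimes p}\cong\OO_{A_1}(\nu^*D)$. Let
\[
X_0=\mathrm{Spec}_{A_1}\Big(\bigoplus_{i=0}^{p-1}\mathcal L^{-i}\Big)
\]
be the associated cyclic cover. Locally it is given by
\begin{equation}\label{eq-cover}
w^p=\varepsilon h,
\end{equation}
where $h$ is a local equation of $D$ on $A$. The surface $X_0$ is integral and Gorenstein, and $\omega_{X_0}$ is the pullback of $\mathcal L^{\otimes(p-1)}$. The grading defines a nonzero global vector field $\partial=w\,\partial/\partial w$ on $X_0$ with $\partial^p=\partial$.

Let $\beta\colon\tilde A\to A$ be the blow up of the singular points of $D$. Let $\Theta$ be the sum of the exceptional curves and let $\tilde D$ be the birational transform of $D$. Define $X$ to be the normalization of $\tilde A$ in $k(X_0)$. It comes with a finite purely inseparable morphism $\rho\colon X\to\tilde A$ of degree $p^2$ and a birational morphism $g\colon X\to X_0$.

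\begin{proposition}\label{smooth}
The surface $X$ is smooth, the vector field $\partial$ is regular on $X$, and
\[
K_X\equiv\rho^*\Big(\Big(1-\frac1p\Big)\tilde D+\Theta\Big).
\]
\end{proposition}

\begin{proof}
Near a point of $A$, choose local parameters $t$ and $y$ on the two factors, and a local parameter $x$ on $E_1$ with $x^p=t$. Then $\varepsilon$ is a function on the first factor, $\varepsilon'=d\varepsilon/dx$ is a unit by \eqref{eq-eps}, and $\partial h/\partial x=0$.

\textbf{Case 1.} \emph{Points which do not lie over $\Theta$.}

Away from $D$, the derivative of $\varepsilon h$ with respect to $x$ is the unit $\varepsilon'h$. At a smooth point of $D$, the derivative with respect to $y$ is $\varepsilon\,\partial h/\partial y$. This is a unit, because the components of $D$ are sections of the first projection. Hence $X_0$ is smooth away from the points over the singular points of $D$. There $g$ is an isomorphism and $\partial$ is regular.

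At a singular point of $D$, take $y$ to be the appropriate translate of $t$. The two branches of $D$ are then $y=0$ and $y=t$, so that
\[
h=\eta\,y(y-t)
\]
for a unit $\eta$ on $A$.

\textbf{Case 2.} \emph{The chart $y=t\xi$ of $\tilde A$.}

Adjoining $x$ to this chart gives a smooth surface with local coordinates $x,\xi$. With $w_1=w/x^2$, equation \eqref{eq-cover} becomes
\begin{equation}\label{eq-chart}
w_1^p=\varepsilon\eta\,\xi(\xi-1).
\end{equation}
Here $\eta$ comes from $\tilde A$, so its derivative with respect to $x$ is zero. If $\xi\neq0,1$, the derivative of the right hand side with respect to $x$ is the unit $\varepsilon'\eta\,\xi(\xi-1)$. If $\xi\in\{0,1\}$, the derivative with respect to $\xi$ is a unit. So \eqref{eq-chart} defines a smooth surface, which is finite over the chart and has function field $k(X_0)$. It therefore coincides with $X$ over this chart. The vector field $\partial=w_1\,\partial/\partial w_1$ is regular on it.

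\textbf{Case 3.} \emph{The remaining point of the exceptional curve.}

This is the point $y=\zeta=0$ of the chart $t=y\zeta$. After adjoining $x$, its complete local ring becomes $k[[x,y,\zeta]]/(x^p-y\zeta)$. Equation \eqref{eq-cover} reads
\[
w^p=\varepsilon\eta(1-\zeta)\,y^2.
\]
Since $p$ is odd, the unit $\varepsilon\eta(1-\zeta)$ has a square root $v$ in this ring. Put $y'=vy$ and $\zeta'=\zeta/v$. Then $x,y',\zeta'$ generate the maximal ideal, and
\[
x^p=y'\zeta',\qquad w^p=y'^2.
\]
Let $r=y'/w^{(p-1)/2}$ and $s=x/r$. Then
\[
y'=r^p,\qquad\zeta'=s^p,\qquad x=rs,\qquad w=r^2.
\]
Hence the complete local ring of $X$ at the point in question is $k[[r,s]]$. From $\partial w=w$ and $\partial x=0$ we get $\partial r=r/2$ and $\partial s=-s/2$. So $X$ is smooth and $\partial$ is regular at this point as well.

It remains to compute $K_X$. Let $\Theta_X$ be the reduced preimage of $\Theta$ in $X$. In the chart of Case 2 it is defined by $x=0$, so $\rho^*\Theta=p\,\Theta_X$. Local generators of $\omega_{X_0}$ and of $\omega_X$ are given by
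\[
\frac{dx\wedge dw}{\frac{\partial}{\partial y}(\varepsilon h)}\qquad\text{and}\qquad\frac{dx\wedge dw_1}{\frac{\partial}{\partial\xi}\big(\varepsilon\eta\,\xi(\xi-1)\big)}.
\]
We have $dx\wedge dw=x^2\,dx\wedge dw_1$. Since $y=x^p\xi$ and $h=x^{2p}\eta\,\xi(\xi-1)$, the first denominator is $x^p$ times the second. So the first generator is $x^{2-p}$ times the second, and
\[
K_X=g^*K_{X_0}-(p-2)\Theta_X.
\]
Now $g^*K_{X_0}\equiv(1-1/p)\rho^*\beta^*D$ and $\beta^*D=\tilde D+2\Theta$. The stated formula follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surface}]
Put $N=(1-1/p)\tilde D+\Theta$. The $2p$ components of $\tilde D$ are pairwise disjoint. Each has self-intersection $-p$ and meets $p$ exceptional curves. Each exceptional curve meets two components of $\tilde D$. Hence
\[
N\cdot Z=1\ \text{ for a component }Z\text{ of }\tilde D,\qquad N\cdot Z=1-\frac2p>0\ \text{ for a component }Z\text{ of }\Theta.
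\]
Every other integral curve on $\tilde A$ meets $\tilde D\cup\Theta$, because $D$ is ample. So $N$ is positive on it too. Moreover
\[
N^2=2p\Big(1-\frac1p\Big)+p^2\Big(1-\frac2p\Big)=p^2-2>0.
\]
Thus $N$ is ample. Since $\rho$ is finite of degree $p^2$, Proposition~\ref{smooth} shows that $K_X$ is ample and that $K_X^2=p^2(p^2-2)$.

The vector field $\partial$ is nonzero, regular on $X$, and satisfies $\partial^p=\partial$. So $\mu_p\subset\Aut(X)$. The morphism $\rho$ is a universal homeomorphism, hence $c_2(X)=c_2(\tilde A)=p^2$ and $\pi_1^{et}(X)=\pi_1^{et}(A)$. Finally, $\beta\rho\colon X\to A$ is generically finite and purely inseparable. Every rational curve on $X$ is contracted by it, so $X$ is not uniruled.
\end{proof}

\end{document}
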